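\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\symg}{{\mathcal S(\g)}}
\newcommand{\sg}{\mathbin{\ast^G_\hbar}}
\newcommand{\sk}{\mathbin{\ast^K_\hbar}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent{\it Proof.\/}}{\hfill$\square$\vskip3mm}

\begin{document}
\noindent\textbf{\large Kontsevich star-product on Poisson subvarieties\\
of the dual of a Lie algebra}
\vskip10mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\g$ be any finite-dimensional Lie algebra and $M$ any smooth algebraic
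Poisson subvariety of $\g^\ast$. We prove that restriction of functions to $M$
deforms into a homomorphism from the Gutt star-product to the Kontsevich
star-product of $M$. For $M=\g^\ast$ this is Dito's equivalence. It follows
that every normal Poisson subvariety of $\g^\ast$ is quantized by a quotient of
the enveloping algebra. The first statement fails for $C^\infty$ submanifolds,
and the second fails without normality.
\end{abstract}

\section{Introduction}

Star-products entered mathematical physics with the work of Bayen, Flato,
Fr{\o}nsdal, Lichnerowicz and Sternheimer \cite{BFFLS}. On the dual $\g^\ast$ of
a Lie algebra, S.~Gutt \cite{Gu} obtained one from the multiplication of the
enveloping algebra. The formality theorem of M.~Kontsevich \cite{Ko03} later
provided a star-product on every Poisson manifold, and a canonical quantization
of every smooth algebraic Poisson variety \cite{Ko01,Ye}.

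G.~Dito \cite{Di99} proved that the two constructions are equivalent on
$\g^\ast$, through an operator made of the traces of powers of the adjoint map;
see also \cite{ABM,Ka}. This operator is now known to be the one in Duflo's
isomorphism \cite{Ko03,Sh}. Dito's conjecture that graphs with cycles can be
removed for all Poisson structures turned out to be false \cite{Di15,Wi14}.

The comparison between the two products makes sense, however, for a large class
of non-linear brackets. A Poisson subvariety $M\subset\g^\ast$ has a Kontsevich
star-product of its own, and one can ask whether it is a quotient of the Gutt
star-product. No general principle guarantees this. For a non-linear ambient
bracket, even a point at which the bracket vanishes may fail to give a quotient
of the Kontsevich algebra \cite{Wi07}. For $\g$ semisimple, no differential
star-product restricts to all coadjoint orbits at once \cite{CGR}. Positive
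results are known in special situations. Fioresi, Lled\'o and Varadarajan
\cite{FLV} construct quotients when the equations of $M$ admit suitable
liftings, as invariant equations do, and suggest that such liftings exist in
general. I.~Losev \cite{Lo} quantizes conical symplectic singularities, and
thereby treats the orbits of semisimple groups.

We answer the question for every smooth algebraic Poisson subvariety
(Theorem~\ref{main}). Nothing is assumed about $\g$, about the rank of the
bracket on $M$, or about the singularities of the closure of $M$. In
consequence, every prime Poisson ideal of $\symg$ with normal quotient deforms
flatly into a two-sided ideal. If the ideal is homogeneous, it is the associated
graded of a completely prime ideal of $U(\g)$.

Dito's argument rests on the covariance of the Kontsevich star-product, which
comes from a count of degrees and from the symmetry of the term in $\hbar^2$. We
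apply the same two ideas to the cohomology of a minimal model of the cone over
$M$. The obstructions have negative degree, while this cohomology lives in
non-negative degrees. The use of terminal models and of their depth is taken
from the work of Namikawa and Losev on symplectic varieties \cite{Na,Lo}, whose
models are smooth in codimension three. In our situation one must prove that the
bracket extends to the model, and one must deal with singularities in
codimension three.

Section~2 recalls the Kontsevich star-product of a variety and establishes three
of its properties. The model of the cone is built in Section~3. Section~4
contains the main theorem, and closes with two counterexamples which show the
role of the hypotheses.

\section{Kontsevich star-product}

We work over $\C$, and varieties are irreducible. Star-products are normalized
by $f\ast g-g\ast f=\hbar\{f,g\}+O(\hbar^2)$, so that our $\hbar$ is the
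$2\hbar$ of \cite{Di99}.

Let $T=\bigoplus_{p\geq0}T^p$ and $D=\bigoplus_{p\geq0}D^p$ be the differential
graded Lie algebras of polyvector fields and of polydifferential operators
vanishing on constants. Here $p$ is the number of arguments, the degree is
$p-1$, and $T^0=D^0=\OO$. Put $D^+=\bigoplus_{p\geq1}D^p$.

\begin{theorem}[Kontsevich]\label{kon}
On a formal affine space, the sum over graphs defines an $L_\infty$
quasi-isomorphism $\UU=(\UU_n)\colon T\to D$ commuting with linear changes of
variables. For $n\geq2$, $\UU_n$ vanishes if all its arguments are vector
fields, or if one of them is a vector field with affine coefficients.
\end{theorem}

See \cite[Sects.~6, 7]{Ko03}; a constant vector field gives a vertex of valence
one, hence a zero weight. The same formulas work on graded affine spaces
\cite{CF}. Let $\tau$ act on $T^p$ by $(-1)^{p-1}$, and on $D^p$ by reversing the
arguments and multiplying by $(-1)^{(p-1)(p-2)/2}$. These are automorphisms of
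$T$ and $D$. Applying the reflection $z\mapsto-\bar z$ of the half-plane to the
weights shows that $\UU$ commutes with $\tau$.

We recall the passage to a smooth variety $N$, following \cite{Ye}. An atlas is a
finite cover by affine open sets $N_i$ with \'etale coordinates. For a set $I$ of
indices, let $N_I$ be the intersection and $\Delta^I$ the simplex with
coordinates $t_i$, $i\in I$. For $L=\OO,T,D$, let $R(L)$ be the complex of
families $a_I\in\Omega(\Delta^I)\otimes L(N_I)$ compatible with restriction to
faces. It computes the hypercohomology of $L$; we write $R^q$ for the part of form
degree $q$. Let $\widehat R(L)$ be the analogous complex of forms on
$\Delta^I\times N_I$ with values in infinite jets of sections of $L$. By the
formal Poincar\'e lemma, $R(L)\to\widehat R(L)$ is a quasi-isomorphism.

The coordinates $x$ of the $i$-th chart define a lifting
$s_i\colon dx\mapsto 1\otimes x-x\otimes1$ of $\Omega^1$ to jets of functions. The
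lifting $\sum t_is_i$ identifies jets with formal series in the fibre
coordinates $y$ of the tangent bundle. In a frame of that bundle, the flat
connection on jets becomes $d+\omega$, where $\omega$ is a $1$-form with values in
formal vector fields. Put
$$
\UU^\omega_n(\gamma_1,\dots,\gamma_n)=\sum_{k\geq0}\frac1{k!}\,
\UU_{n+k}(\omega,\dots,\omega,\gamma_1,\dots,\gamma_n).
$$
By Theorem~\ref{kon} this does not depend on the frame, and one gets
quasi-isomorphisms
\begin{equation}\label{zig}
R(T)\longrightarrow\widehat R(T)\stackrel{\UU^\omega}{\longrightarrow}
\widehat R(D)\longleftarrow R(D).
\end{equation}
Quasi-isomorphisms induce bijections on gauge classes of formal Maurer--Cartan
elements. If $\pi$ is a Poisson structure on $N$, then $\hbar\pi$ therefore
determines a gauge class $K(N)$ in $\hbar R(D)[[\hbar]]$. This class is
independent of the atlas, as one sees by passing to the union of two atlases, and
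it is compatible with \'etale maps. If $N$ is affine, $D(N)\to R(D)$ is a
quasi-isomorphism. Then $K(N)$ is an equivalence class of star-products, and any
member of it is called the Kontsevich star-product $\sk$ of $N$. On $\C^d$ one
recovers the usual formula.

The construction applies equally to complex-valued $C^\infty$ functions on a real
manifold, where it always produces star-products. It commutes with the
restriction from a variety to its real points.

Let $m\in\hbar R(D)[[\hbar]]$ be a Maurer--Cartan element. Its components in
$R^0(D^2)$, $R^1(D^1)$ and $R^2(\OO)$ amount to an associative product $\ast$ on
$R(\OO)[[\hbar]]$, a derivation $\nabla=d+O(\hbar)$, and an element $\Theta$ with
$\nabla^2=[\Theta,\cdot\,]_\ast$ and $\nabla\Theta=0$. The gauge group is a
semi-direct product of two subgroups. The first, $\exp(\hbar R^0(D^1)[[\hbar]])$,
acts by isomorphisms of these data. The second, $\hbar R^1(\OO)[[\hbar]]$, acts by
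the \emph{shifts}
\begin{equation}\label{shift}
\nabla\mapsto\nabla+[a,\cdot\,]_\ast,\qquad
\Theta\mapsto\Theta_a=\Theta+\nabla a+a\ast a .
\end{equation}
We call $m$ \emph{flat} if $\Theta=0$, that is, if $m\in R(D^+)[[\hbar]]$. In that
case the kernel of $\nabla$ in degree $0$ is a sheaf of algebras $A_m$. The algebra
$A_m(N)$ is complete and has no $\hbar$-torsion, and its reduction modulo $\hbar$
embeds in $\OO(N)$. If $m\in K(N)$ and $U\subset N$ is affine, then
$A_m(U)\simeq(\OO(U)[[\hbar]],\sk)$, because $D^+(U)\to R(D^+|_U)$ is a
quasi-isomorphism. In general $K(N)$ has no flat representative, and only defines
a stack of algebroids \cite{Ko01}.

\begin{definition}
Let $\mu\colon N\to\g^\ast$ be a Poisson map. A quantum moment map on $N$ consists
of a flat $m\in K(N)$ and a linear map $\g\to A_m(N)$, $X\mapsto\hat X$, such that
\begin{equation}\label{cov}
\hat X=X\circ\mu+O(\hbar),\qquad
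\hat X\ast\hat Y-\hat Y\ast\hat X=\hbar\,\widehat{[X,Y]}.
\end{equation}
\end{definition}

Changes of atlas are also quasi-isomorphisms for $D^+$ and $\OO$, so this notion
does not depend on the atlas.

\begin{lemma}\label{obs}
Let $m$ be a Maurer--Cartan element with $\Theta=\hbar^k\theta+O(\hbar^{k+1})$.
Then $d\theta=0$. If $H^1(N,\OO)=0$ and $m$ is equivalent to a flat element, then
$[\theta]=0$ in $H^2(N,\OO)$.
\end{lemma}
\begin{proof}
The first claim follows from $\nabla\Theta=0$. Under the hypotheses of the second
there is an $a$ with $\Theta_a=0$. Suppose that $a=\hbar^ja_j+\cdots$ with $j<k$.
Then $da_j=0$, so $a_j=db$. Let $u=1-\hbar^jb$, and replace $a$ by
$u^{-1}\ast a\ast u+u^{-1}\ast\nabla u$. This conjugates $\Theta_a$ and increases
$j$. We may thus take $a=\hbar^ka_k+\cdots$, and then $\theta=-da_k$.
\end{proof}

Given a submersion $c$ from $N$ to the line, let $T_c\subset T$ and $D_c\subset D$
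consist of the operators which differentiate only along the fibres. We call them
tangential.

\begin{lemma}\label{fibre}
If $c$ is one of the coordinates of every chart, then (\ref{zig}) preserves
tangential operators and commutes with their restriction to a fibre $N_0$. If
moreover $c$ is a Casimir function, then $K(N)$ has a tangential representative
which restricts to $K(N_0)$, and a quantum moment map on $N$ induces one on $N_0$.
\end{lemma}
\begin{proof}
In a frame containing $dc$, the jet of $c$ is $c+y_c$. Hence
$\omega=\omega'-dc\,\partial/\partial y_c$ with $\omega'$ tangential. The last term
does not contribute to $\UU^\omega$, by Theorem~\ref{kon}. On tangential arguments
$\UU^{\omega}$ is therefore the formula of the fibres, with $y_c$ as a parameter.
This proves the first statement. Since $R(D_c)\to\widehat R(D_c)$ is a
quasi-isomorphism, we obtain the tangential representative $m$. The flat element
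underlying a quantum moment map is isomorphic to a shift of $m$. Such a shift is
still tangential, so it can be restricted to $N_0$ together with the $\hat X$.
\end{proof}

Koszul complexes have been used to quantize hypersurfaces and complete
intersections in \cite{FK,Pr}. We need the following version, which keeps track of
the Kontsevich class.

\begin{lemma}\label{hyp}
Let $E$ be an affine variety with \'etale coordinates, and let $V=\{c=0\}\subset E$
be a reduced hypersurface with a Poisson bracket on $\OO(V)$. Then $K(V_\reg)$ has
a flat representative.
\end{lemma}
\begin{proof}
Add to $E$ a coordinate $\epsilon$ of degree $-1$, and put
$u=\partial/\partial\epsilon$ and $Q=cu$. Then $(\OO_E[\epsilon],Q)$ is a resolution
of $\OO_V$. Lift the bracket $\pi$ of $V$ to a bivector $\pi_0$ on $E$. Both
$[\pi_0,c]$ and $[\pi_0,\pi_0]$ are divisible by $c$. So there are a vector field
$v$ and a trivector $w$ on $E$ such that
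$$
\Pi=Q+\hbar(\pi_0+\epsilon uv)+\hbar^2\epsilon w
$$
satisfies $[\Pi,\Pi]=\epsilon P$, with $P$ independent of $\epsilon$. Modulo
$\epsilon$, the identity $[\Pi,[\Pi,\Pi]]=0$ reads $cP=0$. Hence $[\Pi,\Pi]=0$.

Let $\widetilde T$ and $\widetilde D$ be the algebras $T$ and $D$ of $E[\epsilon]$,
with $[Q,\cdot\,]$ added to their differentials. For them we have (\ref{zig}) with
$\omega$ replaced by $\omega+Q$. The sums stay finite, since each $Q$ lowers the
number of arguments by one. Let $\widetilde K$ be the class corresponding to
$\Pi-Q$. In the single chart $E$ it is represented by
$\sum_n\UU_n(\Pi,\dots,\Pi)/n!-Q$. The component of this element with no
argument has degree $2$ in $\OO(E)[\epsilon]$, so it vanishes. Thus $\widetilde K$
has a representative in $\widetilde D^+$.

Now restrict to the open set where $dc\neq0$, and use charts containing $c$. For
$L=T,D$ consider the inclusion and the restriction to $c=\epsilon=0$:
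\begin{equation}\label{kos}
\widetilde L\longleftarrow L_c[\epsilon]\longrightarrow L_{V_\reg}.
\end{equation}
Both are quasi-isomorphisms for each fixed number of arguments. The second is a
Koszul resolution. For the first, note that $[Q,\cdot\,]$ sends $\partial_c$ to
$\pm\partial_\epsilon$, and that the free graded commutative algebra on such a pair
has cohomology $\C$. The jet $(c+y_c)\partial_\epsilon$ of $Q$ is an affine vector
field. So, as in Lemma~\ref{fibre}, the maps (\ref{kos}) commute with (\ref{zig}).

The element $\Pi-Q$ lies in the subalgebra
$\prod_{p\geq2}\hbar^{p-1}R(\widetilde T^p)$. Through (\ref{kos}) it corresponds to
a Maurer--Cartan element of the analogous subalgebra for $V_\reg$. For reasons of
degree, such an element is $\hbar$ times a global bivector. This bivector is the
bracket induced on $H^0(\OO[\epsilon],Q)$, namely $\pi$. Hence $\widetilde K$
corresponds to $K(V_\reg)$. Since (\ref{kos}) consists of quasi-isomorphisms for
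$D^+$ as well, $K(V_\reg)$ has a flat representative.
\end{proof}

\section{Poisson cones in $\g^\ast$}

Let $\g$ be a finite-dimensional Lie algebra. A Poisson subvariety of $\g^\ast$ is
a subvariety to which the vector fields $H_X=\{X,\cdot\,\}$, $X\in\g$, are tangent.
In this section $Z$ is a closed Poisson subvariety of dimension $n\geq1$ which is
stable under dilations. Linear functions have weight $1$, so the bracket has
weight $-1$.

We use \cite{KM} for the standard facts on terminal singularities. They are
normal and rational, hence Cohen--Macaulay, and they occur in codimension at least
three.

\begin{lemma}\label{model}
There is a $\C^\ast$-equivariant projective birational morphism $f\colon W\to Z$
such that:
\begin{itemize}
\item[i)] $W$ has terminal singularities, and some multiple $\ell K_W$,
$\ell\geq1$, of its canonical divisor is Cartier and globally generated;
\item[ii)] $f$ is an isomorphism over $Z_\reg$;
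\item[iii)] the spaces $H^i(W,\OO)$ have no negative weights;
\item[iv)] each component of codimension three of the singular locus meets an
affine open set $U$ with a finite surjective map $p\colon V\to U$, \'etale over
$U_\reg$, where $V$ is a normal hypersurface in an affine variety with \'etale
coordinates.
\end{itemize}
\end{lemma}
\begin{proof}
Take a projective resolution $B$ of the projectivization of $Z$, equivariant for
the Zariski closure of the coadjoint group. Let $\mathcal L$ be the pull-back of
$\OO(1)$ to $B$, and let $W_0$ be the total space of $\mathcal L^{-1}$. Then
$W_0\to Z$ is a projective resolution on which the $H_X$ are regular, and
$$
H^i(W_0,\OO)=\bigoplus_{j\geq0}H^i(B,\mathcal L^j),
$$
where the $j$-th summand has weight $j$. Every divisor is big relative to a
birational morphism. So by \cite[Cor.~1.4.2]{BCHM}, a minimal model program for
$W_0$ over the normalization of $Z$ ends with a terminal variety $W$ on which $K_W$
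is relatively nef. Its steps are equivariant because $\C^\ast$ is connected. As $Z$
is affine, the base point free theorem \cite[Thm.~3.24]{KM} gives i). Rationality
of the singularities gives $H^i(W,\OO)=H^i(W_0,\OO)$, whence iii). Over $Z_\reg$
the divisor $K_W-f^\ast K_Z$ is effective and relatively nef, and its support is
the whole exceptional locus. It vanishes by the negativity lemma
\cite[Lemma~3.39]{KM}, which gives ii).

For iv), let $p$ be the index one cover near a general point of the component. It
is \'etale over $U_\reg$ and has a single point over the given one. The variety $V$
is terminal with Cartier canonical divisor \cite[Sect.~5.2]{KM}, and so is its
intersection with $n-3$ general hyperplanes. By Reid's theorem
\cite[Cor.~5.38]{KM}, such a threefold has only hypersurface singularities. Hence
$V$ has embedding dimension at most $n+1$ over a general point of the component,
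and it remains to shrink $U$.
\end{proof}

The bracket may have poles on $W_0$. To see that it has none on $W$, we use the
following criterion of Kebekus and Schnell \cite[Thm.~1.1]{KS}. \emph{Let
$Y\to Z'$ be a resolution of a reduced variety of dimension $n$. A $p$-form
$\alpha$ on $Z'_\reg$ extends to $Y$ if and only if $\alpha\wedge\beta$ and
$d\alpha\wedge\gamma$ extend to $Y$ for all local K\"ahler forms $\beta,\gamma$ on
$Z'$ of degrees $n-p$ and $n-p-1$.}

\begin{lemma}\label{lift}
The Poisson bivector $\pi$ of $Z$ is regular on $W_\reg$.
\end{lemma}
\begin{proof}
We may assume $n\geq2$. Fix a prime divisor $\Sigma\subset W$; it suffices to show
that $\pi$ has no pole along it. Let $W_1\to W$ be a resolution. By Bertini's
theorem there is a section $s$ of $\ell K_W$ whose divisor does not contain
$\Sigma$ and has a smooth pull-back to $W_1$. Adjoin to the function field an
$\ell$-th root $\sigma$ of $s$. Thus $\sigma$ is a rational $n$-form on a smooth
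variety $Y$, proper and generically finite over $W_1$. The map $Y\to W$ is \'etale
over the general point of $\Sigma$, and $\sigma$ is a volume form there. It is
therefore enough to prove that $\alpha=\iota_\pi\sigma$ is regular on $Y$.

If $s'$ is any section of $\ell K_W$, the form $(s'/s)\sigma$ is regular on $Y$.
Indeed, let $z$ be a local equation on $W_1$ of the smooth divisor above. The
squared modulus of the form is bounded by $|z|^{2/\ell-2}$ times a smooth density.
So it is locally integrable, which excludes poles. Now the space
$H^0(W,\ell K_W)=H^0(W_0,\ell K_{W_0})$ is stable under the Lie derivatives
$L_{H_X}$. Consequently, for $X,X'\in\g$, the forms
\begin{equation}\label{forms}
\alpha\wedge dX\wedge dX'=\pm\{X,X'\}\,\sigma,\qquad
d\alpha\wedge dX=\pm L_{H_X}\sigma=\pm\frac{L_{H_X}s}{\ell s}\,\sigma
\end{equation}
are regular on $Y$.

Choose a generator $w$ of $\C(Y)$ over $\C(Z)$ which is integral over $\OO(Z)$.
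Choose also a non-zero $h\in\OO(Z)$ vanishing on the image of the poles of
$\alpha$. After multiplying $w$ by a high power of $h$, the forms $\alpha\wedge dw$
and $d\alpha\wedge dw$ are regular on $Y$. The variety $Y$ is a resolution of
$Z'=\operatorname{Spec}\OO(Z)[w]$, whose K\"ahler forms are generated by $dw$ and the
$dX$. By (\ref{forms}), all the forms $\alpha\wedge\beta$ and $d\alpha\wedge\gamma$ of
the criterion are regular on $Y$. The regularity of the former also shows that
$\alpha$ has no pole on $Z'_\reg$. Hence $\alpha$ is regular on $Y$.
\end{proof}

\section{Quotients of the Gutt star-product}

We keep the cone $Z$ and its model $W$, and put $N=W_\reg$. Since $W$ is
Cohen--Macaulay and $W\setminus N$ has codimension at least three,
\begin{equation}\label{depth}
H^i(N,\OO)=H^i(W,\OO),\qquad i=0,1.
\end{equation}

Let $\C^\ast\times\Z/2$ act as follows. The first factor acts on $N$ and gives
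$\hbar$ the weight $1$. The second acts by $\tau$ together with
$\hbar\mapsto-\hbar$. Then $\hbar\pi$ is invariant. By Sumihiro's theorem \cite{Su},
$N$ has an atlas of invariant open sets with homogeneous coordinates. The liftings
$s_i$ are then equivariant. So are the maps (\ref{zig}) and the usual homotopy for
the Poincar\'e lemma, which is built from the $s_i$. Hence $K(N)$ has an invariant
representative. For such a representative the coefficient of $\hbar^k$ has weight
$-k$. Moreover $\nabla$ is even in $\hbar$, $\Theta$ is odd, and $\hbar\mapsto-\hbar$
turns $\ast$ into the opposite product.

\begin{lemma}\label{flat}
The class $K(N)$ has a flat invariant representative.
\end{lemma}
\begin{proof}
Let $m$ be an invariant representative with $\Theta=\hbar^k\theta+O(\hbar^{k+1})$,
where $k\geq1$ is odd. We claim that $[\theta]\in H^2(N,\OO)$ vanishes.

Let $p\colon V\to U$ be as in Lemma~\ref{model}, and put $V^\circ=p^{-1}(U_\reg)$.
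The bracket lifts to $V^\circ$, and extends to $V$ by normality. By
Lemma~\ref{hyp}, $K(V^\circ)$ has a flat representative. Moreover
$H^1(V^\circ,\OO)=0$, because $V$ is affine and Cohen--Macaulay and
$V\setminus V^\circ$ has codimension at least three. Lemma~\ref{obs} gives
$p^\ast[\theta]=0$. Taking the trace, we find that $[\theta]$ vanishes on $U_\reg$.

Let $W'$ be the union of $N$ and of these sets $U$, and let $S=W'\setminus N$. The
local cohomology sheaves $\mathcal H^i_S(\OO)$ vanish for $i<3$, so the sequence
$$
H^2(W',\OO)\longrightarrow H^2(N,\OO)\longrightarrow H^0(W',\mathcal H^3_S(\OO))
$$
is exact. The image of $[\theta]$ on the right is zero on each $U$, hence is zero.
As $W\setminus W'$ has codimension at least four, $H^2(W',\OO)=H^2(W,\OO)$. Thus
$[\theta]$ comes from $H^2(W,\OO)$. It has weight $-k$, so it vanishes by
Lemma~\ref{model}.

Write $\theta=-db$ with $b$ of weight $-k$. The shift (\ref{shift}) by the invariant
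element $\hbar^kb$ increases the order of $\Theta$. The successive shifts converge
$\hbar$-adically to the required representative.
\end{proof}

\begin{lemma}\label{covar}
Let $m\in K(N)$ be flat and invariant. Each $X\in\g$ has a unique lifting
$\hat X\in A_m(N)$ which has weight $1$ and is even in $\hbar$. These liftings form
a quantum moment map.
\end{lemma}
\begin{proof}
We solve $\nabla\hat X=0$ with $\hat X=X+\sum_{j\geq1}\hbar^{2j}X_j$, where
$X_j\in R^0(\OO)$ has weight $1-2j$. At the $j$-th step the obstruction lies in
$H^1(N,\OO)$ and the ambiguity in $H^0(N,\OO)$, both in weight $1-2j<0$. They vanish
by (\ref{depth}) and Lemma~\ref{model}. The element
$\hbar^{-1}(\hat X\ast\hat Y-\hat Y\ast\hat X)$ of $A_m(N)$ is even, has weight $1$,
and lifts $[X,Y]$. By uniqueness it equals $\widehat{[X,Y]}$.
\end{proof}

Recall that the Gutt star-product $\sg$ is obtained by identifying $\symg[\hbar]$,
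through symmetrization, with the algebra $U_\hbar(\g)$ generated by $\g$ subject to
$XY-YX=\hbar[X,Y]$.

\begin{theorem}\label{main}
Let $\g$ be a finite-dimensional Lie algebra and $M$ a smooth locally closed
Poisson subvariety of $\g^\ast$. Then $M$ has a quantum moment map. In particular
its Kontsevich quantization is a sheaf of algebras $A$, and
\begin{equation}\label{rho}
\rho(X^k)=\hat X\ast\cdots\ast\hat X\quad(k\ \text{factors}),\qquad X\in\g,
\end{equation}
defines a homomorphism $\rho\colon(\symg[[\hbar]],\sg)\to A(M)$ which deforms the
restriction to $M$.

If $M$ is closed, then $A(M)=(\OO(M)[[\hbar]],\sk)$ and $\rho$ is surjective.
Moreover $\rho(f)=(\Phi f)|_M$ for a series $\Phi=1+\sum_{r\geq1}\hbar^r\Phi_r$ of
differential operators on $\g^\ast$, so that
$$
\Phi(f\sg g)|_M=(\Phi f)|_M\sk(\Phi g)|_M .
$$
\end{theorem}
\begin{proof}
Add to $\g$ a central element $z$. In $(\g\oplus\C z)^\ast$ consider
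$$
M'=\{(z\xi,z):\ \xi\in M,\ z\neq0\}.
$$
Its closure $Z$ is a Poisson cone, and $M'$ is open in $Z_\reg$, hence in $N$. By
Lemmas~\ref{flat} and~\ref{covar}, $M'$ has a quantum moment map. On $M'$ the
function $z$ is a Casimir function and a submersion, with $z^{-1}(1)=M$.
Lemma~\ref{fibre} gives a quantum moment map on $M$. By (\ref{cov}) it extends to a
homomorphism on $U_\hbar(\g)$, and this homomorphism is (\ref{rho}).

Suppose that $M$ is closed, hence affine. Then $\rho$ is surjective because it is
so modulo $\hbar$. Write $\rho(e^{sX})=e^{sX}P(sX)$, as formal series in $s$. Then
$$
\frac{d}{ds}P(sX)=e^{-sX}\bigl(\hat X\sk(e^{sX}P(sX))-Xe^{sX}P(sX)\bigr),
\qquad P(0)=1 .
$$
The operator applied to $P$ on the right is $O(\hbar)$. Each of its coefficients is
a differential operator depending polynomially on $s$ and $X$. By induction on $r$,
the coefficient of $\hbar^r$ in $P(X)$ is a polynomial in $X$ with values in
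$\OO(M)$. Lift its coefficients to $\symg$, and let $\Phi_r$ be the differential
operator with this total symbol.
\end{proof}

For $M=\g^\ast$, Lemma~\ref{covar} applies with a single chart and gives
$\hat X=X$. Then (\ref{rho}) is the equivalence operator of \cite{Di99}. For a
general $M$, the last part of the proof shows that $\rho$ is differential on every
affine open set. So if $\g$ and $M$ are defined over $\R$, we also get a
homomorphism between the algebras of complex-valued smooth functions on the real
points.

\begin{corollary}\label{normal}
Let $I\subset\symg$ be a prime Poisson ideal with $\symg/I$ normal. There is a
two-sided ideal $J$ of $(\symg[[\hbar]],\sg)$ whose quotient has no
$\hbar$-torsion and reduces to $\symg/I$ modulo $\hbar$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} to the smooth locus $M$ of the variety of $I$. The algebra
$A(M)/\hbar A(M)$ embeds in $\OO(M)$, which equals $\symg/I$ by normality. Hence
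this embedding is onto, and so is $\rho$. Take $J=\ker\rho$.
\end{proof}

For cones one can put $\hbar=1$.

\begin{corollary}
Let $I\subset\symg$ be a homogeneous prime Poisson ideal. There is a completely
prime ideal $J\subset U(\g)$ with $\sqrt{\gr J}=I$. If $\symg/I$ is normal, then
$\gr J=I$.
\end{corollary}
\begin{proof}
Let $Z$ be the variety of $I$; the case $Z=\{0\}$ is trivial. With $m$ as in
Lemma~\ref{covar}, let $\mathcal B$ be the direct sum of the weight spaces of
$A_m(N)$. Then $\mathcal B/\hbar\mathcal B$ lies between $\OO(Z)$ and its
normalization $\OO(N)$, and $\mathcal B$ has no negative weights. So
$\mathcal A=\mathcal B/(\hbar-1)$ is a filtered algebra with
$\gr\mathcal A=\mathcal B/\hbar\mathcal B$, and it has no zero divisors. The $\hat X$
define a filtered map $U(\g)\to\mathcal A$. Its kernel $J$ is completely prime, and
$\gr J\subset I$. The $U(\g)$-module $\mathcal A$ is finitely generated, has
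associated variety $Z$, and contains $U(\g)/J$. Hence $\sqrt{\gr J}=I$. If $Z$ is
normal, then $\symg\to\gr\mathcal A$ is onto, so its kernel is $\gr J$.
\end{proof}

\subsection{Remarks}

\noindent\textit{i) Corollary~\ref{normal} is false without normality.}
Let $\g=\s\oplus\s'$ be the sum of two copies of $\mathfrak{sl}_3$, identified with
its dual, and let $h=\mathrm{diag}(1,1,-2)$. Let $Z$ be the closure of the union of
the orbits of the points $(th,2th)$, $t\in\C$. It is an irreducible Poisson cone,
and its ring of invariants is $\C[t^2,t^3]$. Suppose that an ideal $J$ as in the
corollary exists, and let $A$ be the quotient.

The $\s$-module $S^3\C^3$ and its dual have no vector fixed by the stabilizer of
$h$. So they do not occur in $\OO(Z)$, and all their copies in $U_\hbar(\s)$ lie in
$J$. Both occur in degree $3$, through the covariant
$\xi\mapsto\det(v,\xi v,\xi^2v)$ and its transpose. Contracting these two copies
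gives a central element $\Delta\in J$, homogeneous of degree $6$, with non-zero
symbol. For the same reason $\Delta$ vanishes in the algebras of twisted
differential operators on $\mathbb P^2$. Their infinitesimal characters are
$(t+\hbar/2,\,t-\hbar/2,\,-2t)$. Choose generators $x,y$ of the centre of
$U_\hbar(\s)$, of degrees $2$ and $3$, which take there the values $t^2-\hbar^2/6$
and $t(t^2-\hbar^2/4)$. Then, up to a scalar,
$$
\Delta=y^2-x^3+\frac{\hbar^4}{48}\,x-\frac{\hbar^6}{864}.
$$
By complete reducibility the invariants of $A$ form a flat deformation of the cusp
$y^2=x^3$, so they are presented by $\Delta=0$. This deformation is trivial modulo
$\hbar^4$. Its Kodaira--Spencer class at order $\hbar^4$, in $\C[x,y]/(y,x^2)$, is
$x/48$. The class is an invariant of the deformation, since in characteristic zero
automorphisms of a trivial deformation lift to the next order.

The same argument applies to $\s'$, whose generators satisfy $x'\equiv4x$ and
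$y'\equiv8y$ modulo $\hbar$. It gives the class $x/(16\cdot48)$, a contradiction.

\medskip
\noindent\textit{ii) Theorem~\ref{main} is false for $C^\infty$ submanifolds.}
Let $\s=\mathfrak{so}(4,1)=\Lambda^2\R^{4,1}$, identified with its dual, and let $G$
be its connected adjoint group. Take orthonormal spacelike vectors $e_1,e_2,e_3$,
and null vectors $n_\pm$ orthogonal to them with $2\langle n_+,n_-\rangle=1$. Let
$\eta(t)=e^{-1/t^2}$, and let $\eta_+$ equal $\eta$ for $t>0$ and $0$ for $t\leq0$.
Put
$$
\gamma(t)=e_1\wedge(n_++\eta^2n_-)+\eta_+\,e_2\wedge e_3,\qquad O_t=G\cdot\gamma(t),
$$
and let $M\subset(\s\oplus\R)^\ast$ be the union of the $O_t\times\{t\}$. All these
orbits have dimension $6$. The orbit $O_0$ is nilpotent. The others are elliptic,
with stabilizer $\mathfrak l=\mathfrak{so}(2)\oplus\mathfrak{so}(2,1)$ for $t<0$ and
$\mathfrak l=\mathfrak u(2)$ for $t>0$.

The set $M$ is a Poisson submanifold. To see this, consider the Slodowy slice
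formed by the points $\xi=e_1\wedge n_++v\wedge n_-+b\,e_2\wedge e_3$, with $v$ in
the span of the $e_i$. It is transverse to all orbits, so it meets $O_t$ in a
discrete set. This set is stable under the rotations of the plane of $e_2,e_3$, so
$v\in\R e_1$ on it. The eigenvalues of $\xi$, together with the vanishing or the time
orientation of the vector dual to $\xi\wedge\xi$, then force $\xi=\gamma(t)$. Thus
$M$ meets the slice along the graph of the smooth curve $\gamma$, which proves our
assertion.

Let $C$ be the quadratic Casimir element of $\s$. Let $\delta$ and
$\delta_{\mathfrak l}$ be the half-sums of the positive roots of $\s$ and
$\mathfrak l$. We claim that, for $t\neq0$, every quantum moment map on $O_t$
satisfies
\begin{equation}\label{cas}
\rho(C)=C(\gamma(t))+\hbar^2\bigl(|\delta_{\mathfrak l}|^2-|\delta|^2\bigr).
\end{equation}
The root of $\mathfrak l$ is short for $t<0$ and long for $t>0$. If $M$ had a quantum
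moment map, then by Lemma~\ref{fibre} and (\ref{cas}) the coefficient of $\hbar^2$ in
$\rho(C)$ would jump at $t=0$, although it is a smooth function on $M$. So it only
remains to prove (\ref{cas}).

First, a quantum moment map of $\s$ on $O_t$ is unique up to inner automorphisms.
The leading term of the difference of two of them is a cocycle
$b\colon\s\to C^\infty(O_t)$. The restrictions of $b$ to the stabilizers form an
invariant family of characters. Since the centre of $\mathfrak l$ has dimension one,
$b_X=\kappa X+\beta(H_X)$ for a constant $\kappa$ and a $1$-form $\beta$. The cocycle
condition says that $d\beta$ is $\pm\kappa$ times the symplectic form. But $O_t$
retracts onto a simply connected compact symplectic submanifold of positive
dimension, an orbit of a maximal compact subgroup. Hence $\kappa=0$ and $\beta$ is
exact, and an inner automorphism removes $b$.

It therefore suffices to exhibit one quantum moment map satisfying (\ref{cas}). Let
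$P\subset G_\C$ be a parabolic subgroup with Levi factor $\mathfrak l_\C$, and let
$\varpi$ be a non-zero character of its Lie algebra $\mathfrak p$. The vector bundle
$N=G_\C\times_P[\mathfrak p,\mathfrak p]^\perp$ is Poisson. It has a Casimir function
$\lambda$ of weight $1$, defined by $\xi|_{\mathfrak p}=\lambda\varpi$, and one of the
fibres of $\lambda$ is the complexification of $O_t$. The spaces $H^i(N,\OO)$ have no
negative weights. So the proofs of Lemmas~\ref{flat} and~\ref{covar} give a quantum
moment map on $N$, for a representative which is invariant and tangential to
$\lambda$. Then $\rho(C)$ is a polynomial in $\lambda$ and $\hbar$, because it commutes
with the $\hat X$, and it is even in $\hbar$.

Over an affine neighbourhood of the base point $o\in G_\C/P$, let $\mathcal B$ be the
sum of the weight spaces of $A_m$. Its part $\mathcal B_0$ of weight zero is the ring
of functions on the neighbourhood. The module
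$\mathcal B\otimes_{\mathcal B_0}\C_o$ is a flat graded deformation of the functions on
the fibre over $o$. By homogeneity, $X\in\mathfrak p$ acts on its generator by
$\lambda\varpi(X)+\hbar\chi(X)$ for some character $\chi$. Write
$\chi+\delta=a\varpi+\delta_{\mathfrak l}$. The value of $C$ on a highest weight vector
gives
$$
\rho(C)=(\lambda+a\hbar)^2|\varpi|^2
+\hbar^2\bigl(|\delta_{\mathfrak l}|^2-|\delta|^2\bigr).
$$
Evenness forces $a=0$. Restricting to the fibre of $\lambda$, and then to its real
points, we obtain (\ref{cas}).

\medskip
The second example depends on a function which vanishes to infinite order. We do
not know whether Theorem~\ref{main} holds for all analytic Poisson submanifolds. Nor
do we have, for a general $M$, a closed expression for $\Phi$ comparable to the one
known for $M=\g^\ast$.

\end{document}
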